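\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\VS}{\mathrm{VS}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gr}{Gr}
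\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Geometric Syzygies of Secant Varieties]{Geometric Syzygies of Canonical Curves\\ and of their Secant Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the linear syzygies of a complex canonical curve $C\subset\PP^{g-1}$ and of all its secant varieties.

A special pencil on $C$ sweeps out a scroll containing $C$, and the resolution of this scroll produces syzygies of $C$ of minimal rank, the scrollar syzygies. Schreyer and von Bothmer proposed:

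\begin{conj}[Geometric Syzygy Conjecture]
Every linear syzygy space of a general canonical curve is spanned by scrollar syzygies.
\end{conj}

For quadrics this goes back to \cite{AM} and \cite{Green}, and the case $g\le 8$ is treated in \cite{vB07}. The main theorem of \cite{vB01} settles the last linear syzygy space when $g$ is even and $C$ is a general hyperplane section of a $K3$ surface whose Picard group is generated by $C$. Kemeny treated the last space of a general curve of even genus in \cite{Ke1}, and proved the whole conjecture in \cite{Ke2}.

Linear series of higher dimension do for the secant varieties what pencils do for the curve. Let $\Sigma_r$ be the closure of the union of the spans of $r$ points of $C$, so that $\Sigma_1=C$. Its ideal starts in degree at least $r+1$. Its linear syzygy spaces are
\[
 K_{p,r}(\Sigma_r)=\Tor_p(\CC[\Sigma_r],\CC)_{p+r},\qquad p\ge1 ;
\]
in the numbering of \cite{vB01} these are the $(p-1)$-st syzygies. A $g^r_{g-p}$ on $C$ gives an $(r+1)\times(p+r)$ matrix of linear forms whose maximal minors vanish on $\Sigma_r$. The end of its Eagon--Northcott complex gives elements of $K_{p,r}(\Sigma_r)$, which we again call scrollar.

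We work with \emph{Petri curves}, that is, curves for which $H^0(A)\otimes H^0(K-A)\to H^0(K)$ is injective for all line bundles $A$. General curves are Petri, and so are general hyperplane sections of a $K3$ surface whose Picard group is generated by the hyperplane class \cite{La}. On a Petri curve, $K_{p,r}(\Sigma_r)$ contains a nonzero scrollar syzygy exactly when
\[
 \rho:=g-(r+1)(p+r)\ge0 .
\]
The best statement one can hope for is therefore:

\begin{conj}\label{full}
If $C$ is a Petri curve and $\rho\ge0$, then the scrollar syzygies span $K_{p,r}(\Sigma_r)$.
\end{conj}

For each $r$ we prove this with at most finitely many exceptions $(g,p)$.

\begin{thm}\label{main}
Let $C$ be a Petri curve of genus $g$, and let $r,p\ge1$ satisfy $\rho\ge0$. Then the scrollar syzygies span $K_{p,r}(\Sigma_r)$ in each of the following cases:
\begin{itemize}
\item[(a)] $\rho\ge r$;
\item[(b)] $p\ge 2r-1$;
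\item[(c)] $r=2$ and $g\ge10$.
\end{itemize}
\end{thm}

\begin{cor}
Let $C$ be a Petri curve of genus $g\ge(r+1)(3r-1)-1$. Then every linear syzygy space of $\Sigma_r$ which contains a nonzero scrollar syzygy is spanned by scrollar syzygies.
\end{cor}

Condition (b) always holds for $r=1$, so the theorem contains the results of \cite{vB01} and \cite{Ke2} quoted above. For $\rho=0$ there are only finitely many $g^r_{g-p}$, and (b) says that finitely many $(p-1)$-uple embedded $\PP^r$'s span the syzygy space. For $r=1$ these are the rational normal curves of \cite{vB01}.

The hypothesis $\rho\ge0$ cannot be dropped. A general curve of genus $8$ is a general linear section of $\Gr(2,6)$ \cite{Mu93}, so its $\Sigma_2$ lies on a Pfaffian cubic, although $\rho=-1$. We fall short of Conjecture \ref{full} in the following cases: the cubics through $\Sigma_2$ in genus $9$, and for $r\ge3$ the pairs with $p\le2r-2$ and $0\le\rho<r$.

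Geometric syzygies of secant varieties were studied by von Bothmer and Hulek for elliptic normal curves \cite{vBH}. For secant varieties of curves embedded with large degree see \cite{ENP}, \cite{CKP} and \cite{AP}.

Here is an outline of the proof. In the spirit of \cite{Vo} and \cite{EL}, we view linear functionals on syzygies as classes in $H^n(C^n,\sO(\Delta))$, where $\Delta$ is the big diagonal. Two structures are then played against each other.
\begin{itemize}
\item[(1)] As $n$ varies, the complexes $R\Gamma(C^n,\sO(\Delta))$ form a complex $M$ of FI-modules \cite{CEF}, to which the structure theory of Sam and Snowden \cite{SS} applies.
\item[(2)] The complex $M$ computes the cohomology of certain tensor constructions on Picard complexes. Since the determinant of a Picard bundle is negative, this cohomology restricts injectively to Brill--Noether loci in low degrees.
\end{itemize}
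The obstructions to spanning turn out to be Tor groups of $M$, and a second application of (2) shows that they vanish if $\rho\ge r\ge2$. The last two sections treat $0\le\rho<r$ and the case $r=1$. The computation of the cohomology of Picard bundles by Fourier transform goes back to \cite{Kempf} and \cite{Mu81}. The use of determinantal resolutions of Brill--Noether loci for spanning problems goes back to \cite{Green}.

\section{Scrollar Syzygies}

Throughout, $C$ is a Petri curve of genus $g$, $V=H^0(K)$ and $V^*=H^1(\sO_C)$. We write $C_n$ for the symmetric product and $\Delta=\sum_{i<j}\Delta_{ij}\subset C^n$. We use the following facts from \cite{ACGH}. If $b=g-e+a-1\ge0$, then $G^{a-1}_e$ is empty or smooth of dimension $g-ab$. For $n\le g$, the divisors with $h^0\ge c+1$ have codimension at least $c(g-n+c)$ in $C_n$.

For a partition $\nu$ put $\nu_{>j}=\nu_{j+1}+\nu_{j+2}+\cdots$. We write $\nu/\lambda\in\HS_q$ (or $\VS_q$) if $\nu/\lambda$ is a horizontal (or vertical) strip with $q$ boxes. Note that
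\begin{equation}\label{strip}
 \nu/\lambda\in\HS\quad\Longrightarrow\quad \nu_{>j}\le\lambda_{>j-1}.
\end{equation}
Schur functors $S_\nu$ of complexes are taken in the graded sense.

In this section $t=p+r$ and $\mu=(p,1^r)$. We denote by $[\mu']$ the irreducible representation of $\fS_t$ belonging to the transposed partition.

\begin{prop}\label{tensors}
Inside $S_{\mu'}V=\Hom_{\fS_t}([\mu'],V^{\otimes t})$ we have
\[
 K_{p,r}(\Sigma_r)=\Hom_{\fS_t}\bigl([\mu'],H^0(C^t,K^{\boxtimes t}(-\Delta))\bigr).
\]
\end{prop}

\begin{proof}
Expand a form on the span of $r$ points of $C$. This shows that the ideal $I$ of $\Sigma_r$ has $I_r=0$, and that $I_{r+1}$ consists of the symmetric tensors vanishing on a diagonal of $C^{r+1}$. By the Koszul complex,
\[
 K_{p,r}(\Sigma_r)=S_{\mu'}V\cap(\Lambda^{p-1}V\otimes I_{r+1}).
\]
Write $[\mu']=\Lambda^{p-1}(\CC^t/\CC)$ and $e=e_1\wedge\dots\wedge e_{p-1}$. Then $\varphi\colon[\mu']\to V^{\otimes t}$ lies in this intersection if and only if $\varphi(e)$ vanishes on $\Delta_{t-1,t}$. The $\fS_{t-2}$-orbit of $e$ spans the invariants of the transposition $(t-1,t)$, and anti-invariant tensors vanish on $\Delta_{t-1,t}$ anyway. So in this case the whole image of $\varphi$ vanishes on $\Delta_{t-1,t}$, hence on $\Delta$.
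\end{proof}

Let $A\in W^r_d\setminus W^{r+1}_d$ with $d=g-t+r$, and let $w_1,\dots,w_t$ be a basis of $H^0(K-A)$. The tensors
\begin{equation}\label{scrollar}
 \det\bigl(w_i(y_j)\bigr)\cdot\sigma(y_1,\dots,y_t),\qquad \sigma\in H^0(A)^{\otimes t},
\end{equation}
vanish on $\Delta$. This gives a map
\[
 \Lambda^tH^0(K-A)\otimes S_\mu H^0(A)\longrightarrow K_{p,r}(\Sigma_r),
\]
which is injective by the Petri condition. Its source is the last term of the Eagon--Northcott complex of the Petri matrix of $A$. It occurs only once in $S_{\mu'}(H^0(A)\otimes H^0(K-A))$, so up to a scalar our map is the one induced by that complex.

\begin{defn}
The images of the elements $w\otimes s^{p-1}\otimes s'$, with $w\in\Lambda^tH^0(K-A)$, $s\in H^0(A)$ and $s'\in\Lambda^{r+1}H^0(A)$, are the \emph{scrollar syzygies}. A class $f\in H^t(C^t,\sO(\Delta))$ \emph{vanishes on $W^r_d$} if it is orthogonal, under Serre duality, to all tensors \eqref{scrollar}.
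\end{defn}

We let $\fS_t$ act on $\sO(\Delta)$ as on rational functions. Serre duality then twists by the sign representation, and we obtain:

\begin{cor}\label{criterion}
The scrollar syzygies span $K_{p,r}(\Sigma_r)$ if every class of type $\mu$ in $H^t(C^t,\sO(\Delta))$ which vanishes on $W^r_d$ is zero.
\end{cor}

We will often use the following standard consequence of the Auslander--Buchsbaum formula for complexes.

\begin{lem}\label{depth}
Let $\sE$ be a perfect complex on a smooth variety and $Z$ a closed subset. Suppose that for each scheme-theoretic point $z\in Z$ the derived fibre of $\sE$ has no cohomology in degrees $<c-\codim z$. Then the local cohomology of $\sE$ along $Z$ vanishes in degrees $<c$.

In particular, let $[F^0\to F^1]$ be a map of vector bundles which is fibrewise injective outside a set of codimension $\ge c$. Then $S^n[F^0\to F^1]$ has no cohomology sheaves in degrees $<\min(n,c)$.
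\end{lem}

\section{Cohomology of $\sO(\Delta)$}

For a family $D$ of effective divisors on $C$ put $P_D=R\pr_*\sO(D)$, and let $\bar P_D$ be the cone of the section $1\colon\sO\to P_D$. Then
\[
 \bar P_D\simeq[\pr_*\sO_D(D)\to V^*\otimes\sO]
\]
in degrees $0,1$, and there are triangles
\begin{equation}\label{triangle}
 S^{s-1}P_D\to S^sP_D\to S^s\bar P_D .
\end{equation}
Using \v Cech complexes for a fixed affine cover of $C$, all this is functorial for inclusions $D\le D'$. Put $N_D=\bar P_D[1]$, so that $S^s\bar P_D=\Lambda^sN_D[-s]$. Where $h^0(D)=1$, the complex $N_D$ is the vector bundle $H^1(\sO(D))$. For the tautological divisor over $C^m$ or $C_m$, Lemma \ref{depth} gives
\begin{equation}\label{bound}
 \sH^i(S^s\bar P_D)=0\quad\text{for } i<\min(s,\,g-m+1).
\end{equation}

An \emph{$R$-module} is a direct sum $F$ of polynomial functors of a vector space $X$, with a natural action of $R=\Sym X$. Passing to multilinear parts identifies $R$-modules with FI-modules \cite{SS}. We write $F_\nu$ for the multiplicity space of $S_\nu$ in $F$, and $F^{(s)}(X)$ for the part of $F(X\oplus\CC x_0)$ of degree $s$ in $x_0$.

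\begin{defn}
Let $M$ be the complex of $R$-modules
\[
 M(X)=\bigoplus_{n\ge0}\bigl(A^{0,\bullet}(C^n,\sO(\Delta))\otimes X^{\otimes n}\bigr)_{\fS_n},
\]
where $A^{0,\bullet}$ is the Dolbeault complex and $X$ acts by pullback along $C^{n+1}\to C^n$. Let $T^i$ be the $i$-th cohomology of the Koszul complex $\Lambda^\bullet X\otimes M(X)$, with $\Lambda^kX$ in degree $-k$.
\end{defn}

For dimension reasons $T^i_\nu=0$ if $i>|\nu|$. Likewise $H^i(M)_\nu\to T^i_\nu$ is bijective for $i=|\nu|$ and surjective for $i=|\nu|-1$. Our main task is to prove that $T^i_\nu=0$ for many $i<|\nu|$.

\begin{lem}\label{stab}
In degree $m$ in $X$, the cone of $x_0\colon M^{(s-1)}\to M^{(s)}$ has no cohomology in degrees $<\min(s,g-m+1)$.
\end{lem}

\begin{proof}
The multilinear part of $M^{(s)}$ is $R\Gamma(C^m,\sO(\Delta)\otimes S^sP_D)$, and $x_0$ is the first map of \eqref{triangle}. Apply \eqref{bound}.
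\end{proof}

\begin{lem}\label{nonneg}
$T^i=0$ for $i<0$.
\end{lem}

\begin{proof}
Let $W$ be a projective variety with a vector bundle $\sE$ and families $D_1,\dots,D_n$ of effective divisors on $C$. Consider the cube of complexes
\[
 I\longmapsto R\Gamma\Bigl(W\times C^I,\ \sE\bigl(\Delta+\textstyle\sum_{j\in I}D_j\bigr)\Bigr),\qquad I\subset\{1,\dots,n\},
\]
where $D_j$ is pulled back along the $j$-th coordinate $y_j$. We show by induction on $n$ that its total cone has no negative cohomology. For $W$ a point and $D_j=0$, this total cone is the multilinear part of the Koszul complex.

Take the cone in the $n$-th direction first, and filter by the poles allowed in $y_n$:
\[
 \sO\subset\sO(D_n)\subset\dots\subset\sO\bigl(D_n+\textstyle\sum_{j\in I,\,j\le k}y_j\bigr)\subset\cdots .
\]
This filtration is compatible with inclusions of subsets $I\subset\{1,\dots,n-1\}$. The first two graded pieces are $(n-1)$-cubes of the same kind, with $\sE$ tensored by $V^*[-1]$ and by $\pr_*\sO_{D_n}(D_n)$. The piece with index $k$ is zero unless $k\in I$, and it is supported on $y_n=y_k$. It is an $(n-2)$-cube of the same kind over $W\times C$, with divisors $D_j+2y_k$ for $j<k$ and $D_j+y_k$ for $j>k$.
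\end{proof}

We need the following results of Sam and Snowden \cite[\S\S2 and 4]{SS} on finitely generated $R$-modules.
\begin{itemize}
\item These modules are noetherian. Each has a finite right resolution by direct sums of free modules $R\otimes S_\nu$ and modules of finite length.
\item In the quotient category by the modules of finite length, all objects have finite length, and the simple objects $L_\lambda$ are indexed by partitions. The image $Q_\nu$ of $R\otimes S_\nu$ is the injective envelope of $L_\nu$. Its constituents are the $L_\lambda$ with $\nu/\lambda\in\HS$, each occurring once.
\item In that category $\Ext^l(L_\nu,L_\lambda)=0$ unless $\lambda/\nu\in\VS_l$.
\end{itemize}
For any $R$-module $F$, let $[F:L_\lambda]$ be the supremum of the multiplicities of $L_\lambda$ in its finitely generated submodules.

The complex $M$ is quasi-isomorphic to a minimal complex of free modules with terms $R\otimes T^i$, its \emph{minimal model}. By Lemma \ref{nonneg} this complex is bounded below.

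\begin{lem}\label{socle}
If $[H^{i-l}(M):L_\lambda]=0$ for all $l\ge0$ and all $\lambda$ with $\lambda/\nu\in\VS_l$, then $T^i_\nu=0$.
\end{lem}

\begin{proof}
Modulo torsion modules, the minimal model is a bounded below complex of injectives. Applying $\Hom(L_\nu,-)$ gives $T^\bullet_\nu$ with zero differential. So $T^i_\nu=\Ext^i(L_\nu,M)$. By assumption all groups $\Ext^l(L_\nu,H^{i-l}(M))$ vanish.
\end{proof}

The next lemma lets us recognize these multiplicities.

\begin{lem}\label{functor}
Let $\Phi$ be an exact functor from $R$-modules to complexes of vector spaces in a fixed finite range of degrees $\le0$, which commutes with filtered colimits. Suppose that $\Phi(F)$ is acyclic for $F$ of finite length. Suppose also that there are numbers $c_\lambda$ such that each $\Phi(R\otimes S_\nu)$ has cohomology only in degree $0$, of dimension $\sum_{\nu/\lambda\in\HS}c_\lambda$. Then $H^0\Phi$ is exact and
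\[
 \dim H^i\Phi(M)=\sum_\lambda c_\lambda\,[H^i(M):L_\lambda].
\]
\end{lem}

\begin{proof}
The finite right resolutions show that $\Phi(F)$ has no negative cohomology if $F$ is finitely generated, hence for all $F$. So $H^0\Phi$ is exact and $H^i\Phi(M)=H^0\Phi(H^iM)$. The formula $\dim H^0\Phi(F)=\sum c_\lambda[F:L_\lambda]$ is additive, and it holds for free modules and for modules of finite length. Therefore it holds in general.
\end{proof}

For example, put $F^{(\infty)}=\varinjlim F^{(s)}$, the limit along $x_0$. Let $\Phi_\lambda(F)$ be the multiplicity complex of $S_\lambda$ in $\Lambda^\bullet X\otimes F^{(\infty)}(X)$. Since $(R\otimes S_\nu)^{(\infty)}=\bigoplus_{\nu/\lambda\in\HS}R\otimes S_\lambda$, the lemma applies. So $[F:L_\lambda]$ is the multiplicity of $S_\lambda$ in $F^{(\infty)}/XF^{(\infty)}$.

\begin{cor}\label{onerow}
If $\lambda_1>i$ and $i+|\lambda|\le g$, then $[H^i(M):L_\lambda]=0$.
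\end{cor}

\begin{proof}
Put $F=H^i(M)$. By Lemma \ref{stab}, $F^{(i)}\to F^{(\infty)}$ is surjective in degree $|\lambda|$. Apply the same lemma with the first basis vector $x_1$ of $X$ in place of $x_0$, and with $s=\lambda_1$, $m=i+\lambda_{>1}$. It shows that the weight $\lambda$ part of $F^{(i)}$ lies in $x_1F^{(i)}$.
\end{proof}

\section{Picard Complexes}

Fix an integer $e$. Let $J=\Pic^e(C)$ and let $\sA$ be a Poincar\'e bundle, normalized at a point of $C$. The Picard complex $P=R\pr_*\sA$ has rank $\chi=e-g+1$. We represent it as
\[
 P=[E^0\to E^1],\qquad E^0=\pr_*\sA(D_0),\quad E^1=\pr_*\bigl(\sA(D_0)|_{D_0}\bigr),
\]
with $D_0$ reduced of large degree. Then $E^1$ is a sum of numerically trivial line bundles, and $\det E^0$ is numerically equivalent to $-\Theta$. By duality $P^*=R\pr_*(K\otimes\sA^{-1})[1]$. Put
\[
 \sB(X)=\bigoplus_{n}S^nP\otimes S^n(P^*\otimes X),\qquad B(X)=A^{0,\bullet}(J,\sB(X)).
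\]
This is a complex of $R$-modules, where $x\in X$ acts as multiplication by $\mathrm{id}_P\otimes x$. On $\sB(X\oplus\CC x_0)$ we also have the operator $\eps$ which contracts a factor $P$ with a factor $P^*\otimes x_0$ in all possible ways. Write $\partial_x$ for the action of $x\,\partial/\partial x_0$. On elements of degree $m$ in $X$ and degree $k$ in $x_0$ we have
\begin{equation}\label{commute}
 [\eps,x]=\partial_x,\qquad[\eps,\partial_x]=0,\qquad[\eps,x_0]=2k+m+\chi .
\end{equation}

We first construct a map from $M$ to $B$. The multilinear part of $B$ in degree $n$ is $R\Gamma(C^n,\sG_n)$, where
\[
 \sG_n=R\pr_{C^n*}\Bigl(S^nP\otimes\bigl((K\otimes\sA^{-1})[1]\bigr)^{\boxtimes n}\Bigr).
\]
The identity of $P$ corresponds to the class $\delta\in H^1(J\times C,P\otimes K\otimes\sA^{-1})$ of the diagonal of $C\times C$. Put $\delta^n=\delta(y_1)\cdots\delta(y_n)\in H^0(\sG_n)$.

\begin{lem}\label{fourier}
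Let $n\le g-2$, and let $Z_n\subset C^n$ be the locus of divisors with $h^0\ge2$.
\begin{itemize}
\item[(a)] The local cohomology of $\sG_n$ along $Z_n$ vanishes in degrees $<g-n$.
\item[(b)] $\sH^q(\sG_n)=0$ for $q<0$, and $\sH^0(\sG_n)\cong\sO(\Delta)$, with $\delta^n$ corresponding to $1$.
\item[(c)] Outside $Z_n$, the sheaf $\sH^q(\sG_n)$ is locally free of rank $\binom{g-n}{q}$, and it is generated by $H^q(J,\sO)\cdot\sH^0(\sG_n)$.
\end{itemize}
\end{lem}

\begin{proof}
For a divisor $\eta$ write $\sA_\eta=\bigotimes_{x\in\eta}\sA_x$. Then $\sG_n[-n]$ is the direct image of the line bundle $\sA_\eta\otimes\sA_\xi^{-1}\otimes K^{\boxtimes n}$ on $J\times C_n\times C^n$, where $(\eta,\xi)\in C_n\times C^n$. Push forward along $J$ first. The result is supported where $\eta\sim\xi$. Near this locus it is computed by translation invariant forms. So it is the Koszul complex $\Lambda^\bullet H^1(J,\sO)\otimes\sO$ on the $g$ coordinates of $\eta-\xi\in\Pic^0(C)$.

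For fixed $\xi$ with $h^0(\xi)=c+1$, these coordinates cut out a locus of codimension $n-c$ in $C_n$. Hence the derived fibre of $\sG_n$ at $\xi$ lies in degrees $\ge-c$. Since $c(g-n+c)-c\ge g-n$ for $c\ge1$, Lemma \ref{depth} gives (a).

Outside $Z_n$ the coordinates generate the ideal of the graph $\Gamma$ of $\pi\colon C^n\to C_n$. The Koszul differential is then the product with $\sum_{j=1}^nz_jv_j$, where the $z_j$ are local equations of $\Gamma$ and the $v_j$ are pointwise independent. This gives (c), and the vanishing in (b) outside $Z_n$. The Gysin map of $J\times\Gamma$ identifies the lowest cohomology sheaf with $\omega_{C^n}\otimes\pi^*\omega_{C_n}^{-1}=\sO(\Delta)$. The class $\delta^n$ is the trace of the class of the diagonal of $C^n\times C^n$, so it corresponds to the Jacobian determinant of $\pi$. Finally (b) extends across $Z_n$ by (a).
\end{proof}

Compute the $\sG_n$ by Dolbeault complexes and fix a form representing $\delta$. Then multiplication by $\delta(y_{n+1})$ is a map of complexes $\pr^{-1}\sG_n\to\sG_{n+1}$. These maps make the global sections of the $\sG_n$ into a complex of $R$-modules, and $\delta$ defines an $R$-linear quasi-isomorphism from $B$ to it. The maps
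\[
 \sO(\Delta)\xleftarrow{\ \simeq\ }\tau_{\le0}\,\sG_n\longrightarrow\sG_n
\]
commute with these multiplications and with permutations. Taking derived global sections, we get a morphism
\[
 \iota\colon M\longrightarrow B
\]
in the derived category of $R$-modules truncated above polynomial degree $g-2$.

For $v\in H^1(\sO_C)$ let $\hat v=v\cup\delta\in\Ext^1(P,P)$ be the cup product with $v$. Then
\begin{equation}\label{hat}
 \iota(v_1\boxtimes\dots\boxtimes v_n)=\hat v_1\cdots\hat v_n,\qquad \hat v\circ\hat v'=0 ,
\end{equation}
the second identity because $H^2(\sO_C)=0$. The map $\theta\colon H^1(\sO_C)\to H^1(\sO_J)$, $v\mapsto\Tr\hat v$, is the differential of $L\mapsto\det R\pr_*(\sA\otimes L)$. Up to sign it is therefore the isomorphism given by the principal polarization.

We now rebuild $B$ from $M$ by adjoining $\eps$ formally.

\begin{defn}
For a complex $F$ of $R$-modules, let $I(F)$ be the cone of the map
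\begin{align*}
 \bigoplus_{s\ge1}\eps^s\otimes F^{(s-1)}&\longrightarrow\bigoplus_{s\ge0}\eps^s\otimes F^{(s)},\\
 \eps^s\otimes f&\longmapsto\eps^s\otimes x_0f-s(s-1+m+\chi)\,\eps^{s-1}\otimes f,
\end{align*}
where $m$ is the degree of $f$ in $X$. On both sides $x\in X$ acts by
\[
 x\cdot(\eps^s\otimes f)=\eps^s\otimes xf-s\,\eps^{s-1}\otimes\partial_xf .
\]
\end{defn}

A direct computation shows that $I(F)$ is a complex of $R$-modules. The powers of $\eps$ filter it by subcomplexes $I^{\le s}(F)$. The $s$-th graded piece is the cone of $x_0\colon F^{(s-1)}\to F^{(s)}$, with the ordinary action of $X$. By \eqref{commute}, the rule $\eps^s\otimes f\mapsto\eps^s(\iota f)$ defines an $R$-linear morphism $I^{\le s}(M)\to B$ in degrees $m\le g-2-s$.

\begin{prop}\label{compare}
Let $m+s\le g-2$, and consider the cone of $I^{\le s}(M)\to B$ in degree $m$ in $X$. If $m+\chi>0$, it has no cohomology in degrees $i\le s$. If $m+\chi=0$, it has none in degrees $m<i\le s$.
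\end{prop}

\begin{proof}
The inclusion $\eps^s\otimes M^{(s)}\subset I^{\le s}(M)$ is a quasi-isomorphism if $m+\chi>0$. If $m+\chi=0$, its cone is built from $M^{(0)}$ and $M^{(0)}[1]$, so it has no cohomology in degrees $>m$. Hence we may replace $I^{\le s}(M)$ by $M^{(s)}$. On multilinear parts, $\eps^s\iota$ is induced by a morphism
\[
 \phi_s\colon\sO(\Delta)\otimes S^sP_D\longrightarrow\sG_m
\]
on $C^m$, and $\phi_s\circ x_0=s(s-1+m+\chi)\,\phi_{s-1}$.

We claim that outside $Z_m$ the map $\phi_q$ is an isomorphism on $\sH^q$. There the source is $\sO(\Delta)\otimes\Lambda^qN_D$. The image of $v_1\wedge\dots\wedge v_q$ is $\eps^q(\delta^m\hat v_1\cdots\hat v_q)$, a sum of contractions. Terms containing some $\hat v_i\circ\hat v_j$ vanish by \eqref{hat}. Terms containing $\hat v_i\circ\delta(y_j)=\pm v_i(y_j)\cup\delta(y_j)$ vanish locally on $C^m$. What remains is a nonzero multiple of $\theta(v_1)\cdots\theta(v_q)\,\delta^m$. By Lemma \ref{fourier}(c) we get a surjection of vector bundles of the same rank. This proves the claim.

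Outside $Z_m$, the map $S^{s-1}P_D\to S^sP_D$ is an isomorphism on $\sH^q$ for $q<s$. So there $\phi_s$ is an isomorphism on $\sH^q$ for $1\le q\le s$. By Lemmas \ref{depth} and \ref{fourier}, the cone of $\tau_{\ge1}\phi_s$ has no local cohomology along $Z_m$ in degrees $<g-m$. Thus this cone has no cohomology sheaves in degrees $\le s$.

Finally, $\sH^0(\phi_s)$ is a scalar endomorphism of $\sO(\Delta)$. It is nonzero if $m+\chi>0$. In any case its cone has no hypercohomology in degrees $>m$.
\end{proof}

\section{Restriction to Brill--Noether Loci}

Let $X=X'\oplus X''$ with $\dim X'=a$. Fix a partition $\alpha$ with exactly $a$ rows and an integer $u\ge0$, and put $n=|\alpha|+u$. For a complex $F$ of $R$-modules, take the part of degree $u$ in $X''$ of the Koszul complex $\Lambda^\bullet X'\otimes F(X)$. Let $Z(F)$ be the multiplicity complex of $S_\alpha X'$ in it. For $0\le k\le a$, it involves $F$ in polynomial degree $n-k$, shifted by $[k]$.

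Put $b=a-\chi$ and assume $b\ge0$. The variety $Y=G^{a-1}_e$ is the zero locus of $\sS\to E^1$ in the Grassmann bundle $\Gr(a,E^0)$, where $\sS$ is the tautological subbundle. On $Y$ we have the complex $Q=[E^0/\sS\to E^1]$ of rank $-b$. Its differential degenerates along the locus $Y'$ where $h^0\ge a+1$. This locus is the image of a $\PP^a$-bundle over $G^a_e$, so it has codimension at least $b+1$.

\begin{prop}\label{restrict}
Suppose $\alpha_1+\dots+\alpha_{a-1}\le b$. The maps $P\to Q$ and $P^*\to\sS^*$ on $Y$ induce a map
\[
 H^i\bigl(Z(B)\bigr)\longrightarrow H^i\bigl(Y,\ S^nQ\otimes S_\alpha\sS^*\otimes S^u(P^*\otimes X'')\bigr),
\]
which is injective for $i\le g-u-a(b+1)$.
\end{prop}

\begin{proof}
We use the geometric technique of \cite{We}. Regard $\Sym(E^{0*}\otimes X')$ as the algebra of functions on $\Hom(X',E^0)$, and restrict to the injective maps, where $X'$ becomes $\sS$. This exhibits $Z(\sB)$ as the termwise direct image of a complex $\sC$ on $\Gr(a,E^0)$, with underlying bundle
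\[
 \bigoplus_{l,k}\Lambda^l(\sS\otimes E^{1*})[l]\otimes\Lambda^k\sS[k]\otimes S^{n-k}P\otimes S_\alpha\sS^*\otimes S^u(P^*\otimes X'').
\]
The first factor is the Koszul resolution of $\sO_Y$, and on $Y$ the next two factors resolve $S^nQ$. So the target of our map is $H^i(\sC)$, and the cone is built from the higher direct images on $J$ of the terms of $\sC$. We estimate their cohomology.

Consider a summand $S_\kappa\sS$ in the term with indices $l,k$. Then $l+k=|\kappa|+|\alpha|$, and for each $j$
\[
 \kappa_1+\dots+\kappa_j\le j(\rank E^1+1)-\alpha_{>a-j}.
\]
Put $q=\rank E^0-a=\rank E^1-b$. By Bott's theorem, a nonzero higher direct image of $S_\kappa\sS$ sits in a degree $jq$ with $1\le j\le a$, and it equals
\[
 S_{(\kappa_1-q,\dots,\kappa_j-q,\,j^q,\,\kappa_{j+1},\dots,\kappa_a)}E^0 .
\]
This is a summand of $(\det E^0)^j\otimes(E^0)^{\otimes c'}\otimes(E^{0*})^{\otimes c}$, where $c=\sum_{h>j}(j-\kappa_h)$. The latter bundle is the direct image, shifted by $[c]$, of a line bundle on $J\times C^{c'+c}$ which is numerically $-j\Theta$ on each copy of $J$. It therefore has no cohomology in degrees $<g-c$.

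The terms of $S^{n-k}P$ and the factors $E^{1*}$ in the Koszul resolution do not lower this bound. The terms of $S^u(P^*\otimes X'')$ lower it by at most $u$. So our summand contributes only in degrees at least
\[
 g-c-u+jq-|\kappa|-|\alpha|\ \ge\ g-u-j(b+1+a-j)-(\alpha_1+\dots+\alpha_{a-j}).
\]
For $j<a$ we have $\alpha_1+\dots+\alpha_{a-j}\le b+1-j\le(a-j)(b+1-j)$. Hence for all $j$ the right hand side is at least $g-u-a(b+1)$.
\end{proof}

\begin{prop}\label{weights}
Let $\lambda$ be a partition and $a\ge2$, with
\[
 \lambda_1+\dots+\lambda_{a-1}\le i<\lambda_1+\dots+\lambda_a .
\]
If $(a+1)(i+\lambda_{>a}+1)\le g+1$ and $i+|\lambda|+a\le g-2$, then $[H^i(M):L_\lambda]=0$.
\end{prop}

\begin{proof}
Take $\alpha=(\lambda_1,\dots,\lambda_a)$, $u=\lambda_{>a}$ and $\dim X''$ large. Choose $e$ so that $b=i+u$. Then $n=|\lambda|\ge b+1$. By Lemma \ref{depth}, $S^nQ$ has no cohomology sheaves in degrees $\le b$. So the target in Proposition \ref{restrict} is zero, and $H^i(Z(B))=0$.

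All polynomial degrees $m$ involved in $Z$ satisfy $m+\chi\ge n-a+\chi=n-b>0$. Put $s=i+a$. By Proposition \ref{compare}, $H^i(Z(I^{\le s}M))$ injects into $H^i(Z(B))$. By Lemma \ref{stab}, it surjects onto $H^i(Z(IM))$. Hence $H^i(Z(IM))=0$.

It remains to check that Lemma \ref{functor} applies to $\Phi=Z\circ I$. If $F$ has finite length, then $I(F)\simeq F^{(\infty)}=0$ in the degrees with $m+\chi>0$. If $F=R\otimes S_\nu$, then the graded pieces of $\Phi(F)$ are parts of the Koszul complex of $F$ with respect to $X'\oplus\CC x_0$. So there is cohomology only in degree $0$, and it is the relevant part of $\Sym X''\otimes S_\nu(X\oplus\CC x_0)$. The lemma therefore applies, with $c_\kappa$ the multiplicity of $S_\alpha X'$ in the part of $\Sym X''\otimes S_\kappa X$ of degree $u$ in $X''$. Since $c_\lambda>0$, we are done.
\end{proof}

\begin{cor}\label{vanish}
Let $\nu$ be a partition with $\ell$ rows, $i\ge0$ and $w\ge a\ge2$. Suppose that
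\begin{itemize}
\item[(i)] $\nu_1+\dots+\nu_a>i$,
\item[(ii)] $i+\nu_{>j}\le w+a-j$ for $2\le j\le a$,
\item[(iii)] $(a+1)(w+1)\le g+1$ and $2i+\nu_{>1}+\ell\le g-2$.
\end{itemize}
Then $T^i_\nu=0$.
\end{cor}

\begin{proof}
The weight $\nu$ part of the Koszul complex of $M$ is filtered by cones of $x_1$, shifted by at most $[\ell-1]$. If $\nu_1\ge i+\ell$, Lemma \ref{stab} gives the result.

Otherwise $i+|\nu|\le g$, and we use Lemma \ref{socle}. Let $\lambda/\nu\in\VS_l$ and $i'=i-l\ge0$. Then $i'+|\lambda|=i+|\nu|$. If $\lambda_1>i'$, apply Corollary \ref{onerow}. If not, let $j$ be minimal with $\lambda_1+\dots+\lambda_j>i'$. Then $2\le j\le\min(a,\ell)$ and
\[
 (j+1)(i'+\lambda_{>j}+1)\le(j+1)(w+1+a-j)\le(a+1)(w+1).
\]
Also $\nu_1\le i$, so $i'+|\lambda|+j\le g-2$. Now apply Proposition \ref{weights}.
\end{proof}

\section{Syzygies of $\Sigma_r$}

For later use we allow more general shapes than hooks. Let $\mu$ be a partition of $t$ with $r+1$ rows and $\mu_{r+1}=1$, and let $\alpha=(\mu_1,\dots,\mu_r)$. Assume $g\ge(r+1)t$. We use the notation of the last section with
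\[
 a=r,\qquad X''=0,\qquad u=0,\qquad e=d=g-t+r,\qquad b=t-1 .
\]
We view $f\in H^i(M)_\mu$ as a highest weight vector in $H^i(M)(X'\oplus\CC x_0)$, with $x_0$ the last basis vector. Then $\eps(\iota f)$ defines a class in $H^i(Z(B))$.

\begin{lem}\label{zero}
Let $r\ge1$ and $f\in H^i(M)_\mu$. Suppose that $i=t-1$, or that $i=t$ and $f$ vanishes on $W^r_d$. Then $\eps(\iota f)=0$ in $H^i(Z(B))$.
\end{lem}

\begin{proof}
We have $i\le g-rt$. By Proposition \ref{restrict} it suffices to show that the restriction of $\eps(\iota f)$ to $Y$ is zero.

We have $\iota f\in H^i(S^tP\otimes S_\mu P^*)$. On $Y$, the composite
\[
 S_\mu P^*\subset S_\alpha P^*\otimes P^*\to S_\alpha\sS^*\otimes P^*
\]
lands in $S_\alpha\sS^*\otimes Q^*$, because $S_\mu\sS^*=0$. So $\iota f$ gives a class $z\in H^i(Y,S^tQ\otimes Q^*\otimes S_\alpha\sS^*)$. The restriction of $\eps(\iota f)$ is the image of $z$ under the contraction $S^tQ\otimes Q^*\to S^{t-1}Q$.

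The degeneracy scheme $Y'$ has the expected codimension $t$. Hence it is Cohen--Macaulay, and $S^{t-1}Q[t-1]$ is the Eagon--Northcott resolution of $\sI_{Y'}\otimes\sL$, with $\sL=\det Q^*$. The open set of $Y'$ where $h^0=r+1$ is dense, and it is a $\PP^r$-bundle over the smooth scheme $W^r_d\setminus W^{r+1}_d$. So $Y'$ is reduced.

The complex $\sE=S^tQ\otimes Q^*[t]$ lies in degrees $\le0$ and is acyclic outside $Y'$. As $t\ge2$, this gives $\Hom(\sE,\sL[1])=0$. The contraction therefore factors as
\[
 \sE\longrightarrow\sH^0(\sE)\longrightarrow\sL|_{Y'}\longrightarrow\sI_{Y'}\otimes\sL[1].
\]
So it is enough to show that $z$ has image zero in $H^{i-t}(Y',\sL\otimes S_\alpha\sS^*)$. This is clear for $i=t-1$.

For $i=t$, the value of this section at a point over $A\in W^r_d\setminus W^{r+1}_d$ depends linearly on the fibre of $\iota f$ at $A$, an element of $\Lambda^tH^1(A)\otimes H^0(A)^{*\otimes t}$. The group $H^t(C^t,\sO(\Delta))$ is a quotient of $V^{*\otimes t}$. So \eqref{hat} shows that this fibre is the pairing of $f$ with the tensors \eqref{scrollar}, which is zero. Since $Y'$ is reduced, the section vanishes.
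\end{proof}

\begin{prop}\label{obstruction}
Let $r\ge2$ and $i\in\{t-1,t\}$. Suppose that $T^{i-1}_\nu=0$ whenever $\nu/\alpha\in\HS_q$ with $q\ge2$.
\begin{itemize}
\item[(a)] If $i=t$, then every $f\in H^t(M)_\mu$ which vanishes on $W^r_d$ is zero.
\item[(b)] If $i=t-1$, then $T^{t-1}_\mu=0$.
\end{itemize}
\end{prop}

\begin{proof}
Let $f$ be as in Lemma \ref{zero}. In both cases we must show that its image in $T^i_\mu$ is zero.

Put $s=i-1+r$, so that $t-1+s\le g-2$. The polynomial degrees involved in $Z$ are $m=t-1-k$ with $0\le k\le r$. They satisfy $m+\chi=r-k\ge0$, and for $k=r$ we have $m<i-1+r$. So $H^i(Z(I^{\le s}M))\to H^i(Z(B))$ is injective by Proposition \ref{compare}. By Lemma \ref{zero}, the class of $\eps\otimes f$ vanishes in $H^i(Z(I^{\le s}M))$.

The $q$-th graded piece of $Z(I^{\le s}M)$ is a part of the Koszul complex of $M(X'\oplus\CC x_0)$. By the branching rule its cohomology is $\bigoplus_{\nu/\alpha\in\HS_q}T^\bullet_\nu$. The hypothesis now shows that $\eps\otimes f$ vanishes already in $H^i(Z(I^{\le1}M))$. Its image in the graded piece $q=1$ is the class of $f$ in $T^i_\mu$.
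\end{proof}

\begin{thm}\label{uniform}
If $r\ge2$ and $\rho\ge r$, then the scrollar syzygies span $K_{p,r}(\Sigma_r)$.
\end{thm}

\begin{proof}
Here $t=p+r$, $\alpha=(p,1^{r-1})$ and $(r+1)(t+1)\le g+1$. Let $\nu/\alpha\in\HS_q$ with $q\ge2$. By \eqref{strip} we have $\nu_{>1}\le t-1$, and $\nu_{>j}\le r+1-j$ for $2\le j\le r+1$. In particular $\nu_1+\dots+\nu_r\ge|\nu|-1\ge t$. Moreover
\[
 2(t-1)+\nu_{>1}+(r+1)\le3t+r-2\le g-2 .
\]
So $T^{t-1}_\nu=0$ by Corollary \ref{vanish} with $(a,w)=(r,t)$. Now apply Proposition \ref{obstruction}(a) and Corollary \ref{criterion}.
\end{proof}

\section{The Last Scrollar Syzygies of $\Sigma_r$}

In this section $r\ge3$, $p\ge2r-1$, $t=p+r$ and $g\ge(r+1)t$. It follows that $r(t+3)\le g+1$ and $3t+r+1\le g-2$. Corollary \ref{vanish} with $(a,w)=(r-1,t+2)$ reads as follows.
\begin{itemize}
\item[$(*)$] Let $\nu$ have $\ell$ rows, with $2i+\nu_{>1}+\ell\le3t+r+1$. If $\nu_1+\dots+\nu_{r-1}>i$, and $i+\nu_{>j}\le t+r+1-j$ for $2\le j<r$, then $T^i_\nu=0$.
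\end{itemize}
This will dispose of all obstructions but two. To treat those, let $\lambda$ be one of the partitions $(p+1,1^{r-1})$ and $(p,2,1^{r-2})$ of $t$. Put $\lambda(k)=(\lambda_1+k,\lambda_2,\dots,\lambda_r)$.

\begin{lem}\label{longer}
If $k\ge2$ and $\nu$ is a partition of $t+k$ dominating $\lambda(k)$, then $T^{t+1}_\nu=0$.
\end{lem}

\begin{proof}
We have $\nu_{>1}\le r$, and $\nu_{>j}\le r-j$ for $2\le j\le r$. So $(*)$ applies unless $k=2$ and $\nu_r=1$.

In that case we use Proposition \ref{obstruction}(b), with $(\nu,r-1,t+2)$ in place of $(\mu,r,t)$. This is allowed since $g\ge r(t+2)$. Let $\alpha$ be $\nu$ without its last box. We need $T^t_\kappa=0$ for $\kappa/\alpha\in\HS$. Such a $\kappa$ has at most $r$ rows, and $\kappa_1+\dots+\kappa_{r-1}\ge t+1$. By \eqref{strip}, $\kappa_{>1}\le t+1$ and $\kappa_{>j}\le r+1-j$ for $2\le j<r$. So $(*)$ applies again.
\end{proof}

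\begin{lem}\label{nosocle}
Let $f\in H^t(C^t,\sO(\Delta))$ be of type $\lambda$. If $f\boxtimes v=0$ in $H^{t+1}(C^{t+1},\sO(\Delta))$ for all $v\in V^*$, then $f=0$.
\end{lem}

\begin{proof}
The classes with this property form a subrepresentation. So we may regard $f$ as a vector of weight $\lambda$ in $H^t(M)(X)$, where $X$ has basis $x_1,\dots,x_r$.

Let $U_k$ be the weight $\lambda(k)$ part of $\Lambda^\bullet X\otimes M(X)$. Represent $V^*$ by harmonic forms. The operations $\boxtimes v$, with the new variable labelled by $x_1$, are anticommuting maps $U_k\to U_{k+1}$ of degree $1$. They make $U=\bigoplus_{k=0}^gS^kV\otimes U_k$ into a complex with quotient $U_0$.

We claim that $H^t(U)=0$. Filter $U$ by the Koszul generators belonging to $x_2,\dots,x_r$. By \eqref{triangle}, each graded piece is, up to a shift by at most $[r-1]$, a summand of the derived global sections of
\[
 \Lambda^{\lambda_1}N_D\to V\otimes\Lambda^{\lambda_1+1}N_D\to S^2V\otimes\Lambda^{\lambda_1+2}N_D\to\cdots
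\]
on some $C^m$ with $m\le r$. Here $\Lambda^jN_D$ sits in degree $j$. The bundle $N_D$ is a quotient of $V^*\otimes\sO$ of rank $g-m$, so this Koszul complex is exact in degrees $<g-m$. As $g-2r+1>t$, the claim follows.

By Lemma \ref{longer}, $H^{t+1}(U_k)=0$ for $k\ge2$. By hypothesis, $f\in H^t(U_0)$ has image zero in $V\otimes H^{t+1}(U_1)$. So $f$ lifts to $H^t(U)=0$.
\end{proof}

\begin{thm}\label{last}
If $r\ge3$, $p\ge2r-1$ and $\rho\ge0$, then the scrollar syzygies span $K_{p,r}(\Sigma_r)$.
\end{thm}

\begin{proof}
As in Theorem \ref{uniform}, we need $T^{t-1}_\nu=0$ for $\nu/(p,1^{r-1})\in\HS_q$ with $q\ge2$. The estimates made there show that $(*)$ applies, unless $q=2$ and $\nu_{r+1}=1$. In that case $\nu=(\lambda,1)$ with $\lambda$ as above.

We first show that the differential of the minimal model has no component
\begin{equation}\label{component}
 R\otimes S_\nu\otimes T^{t-1}_\nu\longrightarrow R\otimes S_\lambda\otimes T^t_\lambda .
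\end{equation}
The functor $T^t$ starts in polynomial degree $t$, where it equals $H^t(M)$. So the differential of a multilinear element of $T^{t-1}$ of degree $t+1$ is a relation
\[
 \sum_{j=1}^{t+1}\pi_j^*f_j=0\quad\text{in }H^t(C^{t+1},\sO(\Delta)),
\]
where $\pi_j$ forgets $y_j$ and $f_j\in H^t(C^t,\sO(\Delta))$. Take the cup product with $v(y_k)$, for $v\in V^*$. The terms with $j\ne k$ come from $H^{t+1}(C^t,\sO(\Delta))=0$. Hence $f_k\boxtimes v=0$. By Lemma \ref{nosocle}, $f_k$ has no component of type $\lambda$. So \eqref{component} is zero.

Now apply the exact functor $H^0\Phi_\lambda$ to the minimal model. We get a complex with terms $\bigoplus_{\kappa/\lambda\in\HS}T^i_\kappa$, whose cohomology has dimension $[H^i(M):L_\lambda]$. We make three observations.
\begin{itemize}
\item By minimality, $T^{t-1}_\nu$ can only map to $T^t_\lambda$. So it consists of cycles.
\item The term of degree $t-2$ is zero by $(*)$. Indeed $\kappa_1+\dots+\kappa_{r-1}\ge t-1$, $\kappa_{>1}\le t$, and $\kappa_{>j}\le r+2-j$ for $2\le j<r$.
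\item The cohomology in degree $t-1$ is zero, by Proposition \ref{weights} with $a=r$.
\end{itemize}
Therefore $T^{t-1}_\nu=0$.
\end{proof}

\section{Syzygies of $C$ and of $\Sigma_2$}

For $r\le2$ we combine Lemma \ref{zero} with a direct argument on symmetric products. Write $N_n$ for $N_D$ when $D$ is the tautological divisor of degree $n$. For $m\ge1$ and $c\in\{0,1\}$ put
\[
 E^k_n(m,c)=H^k\bigl(C^c\times C_{n-c},\ K^{\boxtimes c}\otimes\Lambda^mN_n\bigr).
\]
Define $h\colon E^k_n\to E^k_{n+1}$ as follows: pull back to $C^{n+1}$, apply $N_n\to N_{n+1}$, and average over $\fS_{n+1-c}$. This map is defined on the level of complexes. We assume $g\ge4$, so $N_1$ and $N_2$ are vector bundles.

\begin{lem}\label{hecke}
Let $k\in\{0,1\}$.
\begin{itemize}
\item[(a)] The cone of $h$, from level $n$ to level $n+1$, has no cohomology in degrees $<\min(n-c-m,\ g-2m+1)$.
\item[(b)] $E^k_{c+1}\to E^k_n$ is injective for $c<n<g-m$.
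\item[(c)] If $g>2m+k+c$, then $E^k_{c+1}\to E^k_n$ is injective for all $n>c$.
\end{itemize}
\end{lem}

\begin{proof}
(a) By \eqref{triangle}, $\Lambda^mN_n[-m]$ is the cone of $S^{m-1}P_D\to S^mP_D$. The K\"unneth formula on $C^c\times C_{n-c}\times C_j$ gives
\[
 R\Gamma(K^{\boxtimes c}\otimes S^jP_D)=R\Gamma\bigl(C_j,\ (R\pr_*K(\xi))^{\otimes c}\otimes S^{n-c}P_\xi\bigr),
\]
where $\xi$ is the tautological divisor over $C_j$. On the right, $h$ is the first map of \eqref{triangle}. Apply \eqref{bound} for $j=m-1$ and $j=m$.

(b) Put $n_0=g-m$. It suffices to treat $n=n_0-1$. There is a natural map $\Lambda^mN_{n_0}\to\det N_{n_0}=\omega_{C_{n_0}}$. Given $f\in E^k_{c+1}$ and $c<j\le n_0$, pull $f$ back along the first $c$ coordinates and the $j$-th one. We get classes
\[
 f_j\in H^k(C^{n_0},K^{\boxtimes c}\otimes\det N_{n_0}),
\]
which are permuted by $\fS_{n_0-c}$. The direct image of $\det N_{n_0}$ under $C^{c+1}\times C_{n_0-c-1}\to C^{c+1}$ is
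\[
 \det N_{c+1}\otimes\Lambda^{n_0-c-1}N_{c+1}^*=\Lambda^mN_{c+1}.
\]
Since $k\le1$, the Leray spectral sequence shows that $f\mapsto f_j$ is injective. If $f$ dies in $E^k_{n_0-1}$, then $\sum_{j\ne n_0}f_j=0$. By symmetry $\sum_{j\ne l}f_j=0$ for every $l$. So all $f_j$ vanish.

(c) follows from (a) and (b).
\end{proof}

\begin{thm}\label{rone}
If $g\ge2p+2$, then the scrollar syzygies span $K_{p,1}(C)$.
\end{thm}

\begin{proof}
Let $f\in H^{p+1}(M)_{(p,1)}$ vanish on $W^1_d$, where $d=g-p$. Represent $f$ by $\beta=\sum w\otimes v\in\Lambda^pV^*\otimes V^*$. Here $Y=C_d$ and $P\otimes\sS^*=P_D$. The class $\theta(v)$ restricts to $\pm\sum_jv(y_j)$ on $C_d$. By \eqref{hat}, the restriction of $\eps(\iota f)$ is
\[
 \pm\sum\theta(v)\,w\in E^1_d(p,0).
\]
This is a nonzero multiple of $h^{d-1}(\bar\beta)$, where $\bar\beta$ is the image of $\beta$ in $H^1(C,\Lambda^pN_1)$. So $\bar\beta=0$ by Lemmas \ref{zero} and \ref{hecke}(c). The dual space $H^0(\Lambda^pN_1^*\otimes K)$ contains all tensors in $\Lambda^pV\otimes V$ which vanish on $\Delta$. Hence $f=0$.
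\end{proof}

For $\Sigma_2$ we need to know the groups $E^k_n(m,0)$ more precisely.

\begin{lem}\label{small}
Write $E^k_n=E^k_n(m,0)$.
\begin{itemize}
\item[(a)] If $g\ge2m+1$, then $E^0_n=\Lambda^mV^*$ for $n=1$ and for $n\ge m$.
\item[(b)] If $g\ge2m+3$, then $E^1_1\to E^1_n$ is bijective for $n\ge m+1$.
\end{itemize}
\end{lem}

\begin{proof}
(a) On $C_{g-m}$, the complex $\Lambda^mN_{g-m}$ is the Eagon--Northcott resolution of a subsheaf of $\omega=\omega_{C_{g-m}}$, and $\Lambda^mV^*\to H^0(\omega)$ is bijective. This settles $n=g-m$. The other cases follow from Lemma \ref{hecke}(a) and (c).

(b) By Lemma \ref{hecke} it suffices to show $\dim E^1_n\le\dim E^1_1$ for $n=g-m-1$. Put $\omega=\omega_{C_n}$. Outside $C^1_n$, which has codimension at least $m+2$, we have $\Lambda^mN_n\cong N_n^*\otimes\omega$. By Lemma \ref{depth}, $E^1_n$ injects into $H^1(N_n^*\otimes\omega)$. The latter group is the kernel of the integration map
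\[
 H^1\bigl(C_n\times C,\ (\omega\boxtimes K)(-\sD)\bigr)\longrightarrow H^0(\omega)=\Lambda^nV,
\]
where $\sD$ is the universal divisor. This map is surjective: by the Gysin map of $C_n\times\{y\}$, its image contains $\Lambda^nH^0(K-y)$ for each $y\in C$.

The first two direct images on $C$ of $(\omega\boxtimes K)(-\sD)$ are
\[
 K\otimes\Lambda^nN_1^*=\Lambda^mN_1\quad\text{and}\quad K\otimes\Lambda^{n-1}N_1^*=\Lambda^{m+1}N_1 .
\]
By (a), $h^0(\Lambda^{m+1}N_1)=\dim\Lambda^nV$. So the kernel has dimension $h^1(\Lambda^mN_1)$.
\end{proof}

Let $\sY$ be the cokernel of the injection $\Lambda^pN_n\to V\otimes\Lambda^{p+1}N_n$ given by the identity in $V\otimes V^*$.

\begin{lem}\label{generate}
If $g\ge2p+8$ and $n\ge p+3$, then $H^1(C_n,\sY)$ is spanned by the image of $V\otimes\Lambda^{p+1}V^*\otimes H^1(C_n,\sO)$.
\end{lem}

\begin{proof}
The statement is true on $C_1=C$, because $H^1$ is right exact there. So it suffices to show that $h^{n-1}\colon H^1(C,\sY)\to H^1(C_n,\sY)$ is surjective. By Lemma \ref{hecke}(a) we may take $n=p+3$. Then $N_n$ is a vector bundle of rank $>p+4$. On both $C$ and $C_n$, the Koszul complex breaks into exact sequences
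\[
 0\to\sY_k\to S^kV\otimes\Lambda^{p+k}N\to\sY_{k+1}\to0\qquad(k=2,3,4),
\]
with $\sY_2=\sY$. Let $D^i(-)$ denote the cohomology of the cone of $h^{n-1}$. Lemmas \ref{hecke}(b) and \ref{small} give
\[
 D^{-1}(\sY_4)=0,\qquad D^0(\Lambda^{p+3}N)=0,\qquad D^1(\Lambda^{p+2}N)=0 .
\]
Hence $D^0(\sY_3)=0$, and then $D^1(\sY_2)=0$.
\end{proof}

\begin{thm}\label{rtwo}
If $g\ge3p+6$ and $g\ge10$, then the scrollar syzygies span $K_{p,2}(\Sigma_2)$.
\end{thm}

\begin{proof}
The hypotheses imply $g\ge2p+8$. Put $m=p+1$ and $d=g-p$. Let $f\in H^{p+2}(M)_{(p,1,1)}$ vanish on $W^2_d$. Represent $f$ by a highest weight vector
\[
 \beta=\sum\gamma\otimes v\in(\Lambda^pV^*\otimes V^*)\otimes V^*,
\]
so that each $\gamma$ may be taken in the kernel of the wedge product.

\emph{Step 1: a relation on $C_d$.} Pull back the weight $(p,1)$ part of $\Lambda^\bullet X'\otimes\sB(X')$ to $C_d$. Evaluate the factors $P^*\otimes x_1$ on the canonical section, and divide the factors $P$ by it. This gives a map to $\sZ[-m]$, where
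\[
 \sZ=\mathrm{cone}\bigl(\Lambda^pN_d[1]\xrightarrow{\ \delta\ }\Lambda^mN_d\otimes P_D^*\bigr).
\]
For $\gamma=\sum w\otimes v'$ put $\tilde\gamma=\sum w\cdot\hat v'\in H^0(\Lambda^mN_d\otimes P_D^*)$. By \eqref{hat} and Lemma \ref{zero},
\begin{equation}\label{relation}
 \sum\theta(v)\,\tilde\gamma=0\quad\text{in }H^1(C_d,\sZ).
\end{equation}

\emph{Step 2: lifting the relation.} Let $\sD\cong C\times C_{d-1}$ be the universal divisor. The triangle
\[
 R\Gamma(C,K)\otimes\sO\to\pr_*(K|_\sD)\to P_D^*
\]
gives a map $\Lambda^mN_d\otimes\pr_*(K|_\sD)\to\sZ$. The image of $\delta$ in $H^0(N_d\otimes R\Gamma(C,K))$ is the identity in $V^*\otimes V$. So the fibre of this map is $\sY\oplus\Lambda^mN_d\otimes H^1(K)[-1]$.

For $\eta\in H^0(C,K\otimes\Lambda^mN_1)$ and $v\in V^*$ we have a class $\eta\boxtimes v\in E^1_2(m,1)$. Note that $E^1_1(m,1)=H^0(\Lambda^mN_1^*)^*=0$. Hence
\[
 \theta(v)\,h^{d-1}(\eta)=\pm(d-1)\,h^{d-2}(\eta\boxtimes v).
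\]
By the same vanishing and Lemma \ref{small}(a), the second summand of the fibre has image zero in $E^1_d(m,1)$. So Lemma \ref{generate} shows that the kernel of $E^1_d(m,1)\to H^1(\sZ)$ is spanned by the classes $h^{d-2}(\eta\boxtimes v)$ with $\eta\in V\otimes\Lambda^mV^*$.

Now consider the exact sequence on $C$
\begin{equation}\label{sequence}
 0\to\Lambda^pN_1\to K\otimes\Lambda^mV^*\to K\otimes\Lambda^mN_1\to0 .
\end{equation}
Since $\gamma$ is in the kernel of the wedge product, its image in $H^1(\Lambda^pN_1)$ is the coboundary of some $\gamma^\sharp\in H^0(K\otimes\Lambda^mN_1)$. On $C_d\times C$, the sequence \eqref{sequence} maps to the triangle
\[
 \Lambda^mN_d\otimes\bigl(K(-\sD)\to K\to K|_\sD\bigr).
\]
The resulting map $\Lambda^pV^*\otimes\sO\to\Lambda^mN_d\otimes K(-\sD)$ is the product with $\delta$. Indeed, the two maps agree in $\Lambda^mN_d\otimes K$, and $E^{-1}_d(m,1)=0$ by \eqref{bound}. So $h^{d-1}(\gamma^\sharp)$ maps to $\pm\tilde\gamma$.

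By \eqref{relation} and Lemma \ref{hecke}(c), we conclude that in $E^1_2(m,1)$ the class $\sum\gamma^\sharp\boxtimes v$ is a sum of classes $\eta\boxtimes v$ with $\eta\in V\otimes\Lambda^mV^*$.

\emph{Step 3: conclusion.} On $C\times C$, the pullback of \eqref{sequence} from the first factor maps to the exact sequence
\[
 0\to\Lambda^pN_2(\Delta)\to K\boxtimes\Lambda^mN_1\to\pr_1^*K\otimes\Lambda^mN_2\to0 .
\]
Its coboundary map kills the classes $\eta\boxtimes v$ with $\eta\in V\otimes\Lambda^mV^*$. Up to sign, it sends $\sum\gamma^\sharp\boxtimes v$ to the image of $\beta$ in $H^2(C\times C,\Lambda^pN_2(\Delta))$. So this image is zero. The Serre dual group contains all tensors in $\Lambda^pV\otimes V\otimes V$ which vanish on the diagonals of $C^{p+2}$. Hence $f=0$, and Corollary \ref{criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $r=1$ this is Theorem \ref{rone}. For $r=2$, each of the three conditions implies $g\ge10$, so Theorem \ref{rtwo} applies. For $r\ge3$, case (a) is Theorem \ref{uniform} and case (b) is Theorem \ref{last}.
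\end{proof}

\end{document}
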